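\documentclass[12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\ed}{\operatorname{ed}}
\newcommand{\fr}{\operatorname{fr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathsf{T}}

\title{On the time complexity of batched nearest neighbors under edit distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study approximate nearest neighbors and closest pairs among $n$ strings of length at most $m$ under edit distance.
For general inputs, the best published approximation factor in truly subquadratic time is $2^{O(\sqrt{\log m\log\log m})}$, from the embedding of Ostrovsky and Rabani.
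We give randomized algorithms with small constant factors:
\begin{itemize}
\item A batch of $n$ nearest neighbor queries can be answered within factor $3+\epsilon$ in time $n^{1.9+o(1)}m^{O(\log\log m)}$. This is truly subquadratic for lengths up to $n^{\Omega(1/\log\log n)}$.
\item Within a single set, the closest pair and the nearest neighbor graph can be approximated within factor $2+\epsilon$ in the same time.
\item Factors exactly $3$ and $2$ are possible in time $n^{1.9+o(1)}m^{O(\log m)}$.
\item The last bound also holds for the discrete Fr\'echet distance over $\ell_\infty$. There both factors are optimal under the Orthogonal Vectors Hypothesis.
\end{itemize}
The proofs have two ingredients.
First, we enclose metric balls in Boolean formulas so that distant balls get formulas that are disjoint for a purely syntactic reason.
Second, we show that $n$ such formulas can be evaluated on $n$ inputs in subquadratic time, by solving one small linear system per input and multiplying rectangular matrices.
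\end{abstract}

\section{Introduction}

Steinegger and S\"oding~\cite{SS18} report on clustering a collection of $1.6$ billion protein sequence fragments obtained from metagenomic samples.
The fragments are short, and aligning two of them by dynamic programming is cheap.
The difficulty is that there are more than $10^{18}$ pairs.
Tools that work at this scale align only the pairs that pass a filter, for example those that share a selected short substring.
Such filters do well on typical data, but they can miss a close pair or let almost every pair through.
This paper is about the worst case: how well can we find the neighbors of every string without examining nearly all pairs?

\paragraph{Batched nearest neighbors}

The \emph{edit distance} $\ed(x,y)$ is the least number of insertions, deletions and substitutions of symbols that turn $x$ into $y$.
In the \emph{batch $(c,k)$-NN} problem the input is a set $A$ of $n$ queries and a set $B$ of $n$ data points.
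For every $a\in A$ we must return $k$ points of $B$ within distance $c\,r_k(a)$ of $a$, where $r_k(a)$ is the $k$th smallest distance from $a$ to a point of $B$.
In the \emph{$(c,k)$-NN graph} problem there is only one set, and each point looks for neighbors among the other points.
For $k=1$, a solution to these problems gives a $c$-approximate bichromatic and monochromatic \emph{closest pair}, respectively.

A running time is \emph{truly subquadratic} if it is $O(n^{2-\delta})$ for a constant $\delta>0$.
In Hamming space this is achievable for every constant $c>1$~\cite{IM98}.
For edit distance on strings of length $m$, the standard route is to embed into $\ell_1$, which costs a factor $2^{O(\sqrt{\log m\log\log m})}$~\cite{OR07}.
Rubinstein~\cite{Rub18} proved conditional hardness for factors close to $1$, and pointed out how far the algorithms for edit distance are from this bound.
He also explained that the triangle inequality stops gadget reductions from proving hardness beyond factor~$3$, even for edit distance.
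This leaves the question of whether large constant factors are hard for a reason that such reductions miss, or whether a truly subquadratic algorithm exists.

\paragraph{Model of computation}

We use a randomized word RAM with words of $O(\log n)$ bits.
Symbols and coordinates are integers of $L=O(\log n)$ bits, and we assume $m\ge4$.
Running times are in expectation.
Answers are correct \emph{with high probability}, meaning $1-n^{-C}$ for any desired constant $C$.
Logarithms are to base~$2$.

\subsection{Our results}

We show that the factor suggested by the triangle inequality is achieved by an algorithm.
Table~\ref{table:results} compares our bounds with those obtained by running $n$ queries on known data structures.

\begin{table}[t]
\begin{center}
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{c|c|c|c}
{\bf Distance} & {\bf Factor} & {\bf Time} & {\bf Reference}\\
\hline\hline
edit & $2^{O(\sqrt{\log m\log\log m})}$ & $n^{1+\epsilon}m^{O(1)}$ & \cite{OR07}\\
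\hline
edit & $c$ & $3^r n^{1+1/c}m^{O(1)}$ & \cite{McC21}\\
\hline
edit & $3+\epsilon$ & $n^{1.9}m^{O(\log\log m)}$ & Theorem~\ref{thm:edit}\\
\hline
edit & $3$ & $n^{1.9}m^{O(\log m)}$ & Theorem~\ref{thm:edit}\\
\hline\hline
Fr\'echet & $O(m)$ & $n\,m^{O(1)}$ & \cite{DS17}\\
\hline
Fr\'echet & $1+\epsilon$ & $n\,2^{O(m)}$ & \cite{FFK20}\\
\hline
Fr\'echet & $3$ & $n^{1.9}m^{O(\log m)}$ & Theorem~\ref{thm:frechet}\\
\hline
\end{tabular}
\end{center}
\caption{Total time for $n$ queries on $n$ strings or curves of length $m$, omitting factors $n^{o(1)}$. The parameter $\epsilon>0$ and the dimension of the curves are constants. The earlier bounds are stated for a given search radius $r$.}\label{table:results}
\end{table}

\begin{theorem}[Edit distance]\label{thm:edit}
Let $0<\epsilon\le1$ and $k\le n^{2/5}$.
For strings of length at most $m$ under edit distance, batch $(3+\epsilon,k)$-NN and the $(2+\epsilon,k)$-NN graph problem can be solved in time
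\[
n^{1.9+o(1)}\,m^{O(\log\log m+\log(1/\epsilon))}\enspace .
\]
Batch $(3,k)$-NN and the $(2,k)$-NN graph problem can be solved in time $n^{1.9+o(1)}m^{O(\log m)}$.
\end{theorem}

\begin{theorem}[Discrete Fr\'echet distance]\label{thm:frechet}
Let $k\le n^{2/5}$.
For curves with at most $m$ vertices in $d$-dimensional $\ell_\infty$ space, under the discrete Fr\'echet distance, batch $(3,k)$-NN and the $(2,k)$-NN graph problem can be solved in time $n^{1.9+o(1)}d^{O(1)}m^{O(\log m)}$.
\end{theorem}

Both follow from a theorem that does not mention a metric.
Informally, two Boolean formulas are \emph{separated} if one can see that they have no common satisfying assignment by taking them apart one gate at a time (Definition~\ref{def:separated}).

\begin{theorem}[Batch evaluation of separated formulas]\label{thm:formulas}
Consider a list of at most $n$ formulas of size at most $N$, in which all but $\Delta$ ordered pairs of distinct members are separated.
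Given at most $n$ assignments, all pairs $(F,b)$ with $F(b)=1$ can be listed in time
\[
\left(n^{1.9}+n^{0.4}\Delta\right)n^{o(1)}N^{O(1)}\enspace .
\]
\end{theorem}

\paragraph{Discussion.}
For every fixed $\epsilon>0$ there is a constant $\gamma>0$ such that factor $3+\epsilon$ takes time $O(n^{1.91})$ for all $m\le n^{\gamma/\log\log n}$.
For factor exactly $3$ the corresponding range is $m\le 2^{\gamma\sqrt{\log n}}$.
Nothing is assumed about the distances or about the structure of the strings.
In these ranges, the obstacle described in~\cite{Rub18} is therefore not a weakness of gadget reductions: there is no quadratic hardness to prove.
For the Fr\'echet distance, known reductions show that neither of our two factors can be lowered under the Orthogonal Vectors Hypothesis (Section~\ref{sec:frechet}).

The results have two limitations.
The dependence on $m$ is slightly superpolynomial, so lengths $m=n^{\Omega(1)}$ are not covered.
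Also, the algorithms rely on fast matrix multiplication and need the queries in a batch.

\subsection{Related work}

\paragraph{Nearest neighbors under edit distance}

The distortion of the embedding in~\cite{OR07} was recently shown to be optimal up to the constant in the exponent~\cite{OAIl1}, so embedding the whole metric into $\ell_1$ cannot give a constant factor.
Indyk~\cite{Ind04} used product metrics to obtain, for each fixed $\gamma>0$, a constant factor with space exponential in $m^\gamma$.
McCauley~\cite{McC21} gave a locality-sensitive hash function that works for any factor, at a cost exponential in the search radius.

A separate line of work approximates the edit distance of \emph{one} pair of long strings, within a constant factor~\cite{CDGKS18} and recently within $1+\epsilon$ in almost linear time~\cite{OAIed}.
This lowers the cost of a comparison, but not the number of comparisons.
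If closeness is measured by the length of a longest common subsequence, for which there is no triangle inequality, then approximating the closest pair is as hard as finding it exactly~\cite{CGLRR19}.

\paragraph{Nearest neighbors among curves}

For the discrete Fr\'echet distance, Indyk~\cite{Ind02} obtained factor $O(\log m+\log\log n)$ with space exponential in $\sqrt m$.
Driemel and Silvestri~\cite{DS17} obtained factor $O(m)$ with polynomial dependence on $m$.
Filtser et al.~\cite{FFK20} obtained factor $1+\epsilon$ with space exponential in $m$.

\paragraph{Algorithms based on matrix multiplication}

Valiant~\cite{Val15} showed how to find correlated vectors by adding up groups of vectors and multiplying the resulting matrices.
Alman et al.~\cite{ACW16} developed this approach further for offline nearest neighbors in Hamming and Euclidean space.
In these algorithms a low-rank matrix that highlights the close pairs comes from a low-degree polynomial.
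Ours comes from linear systems built on a random sample of the input.
To find its large entries we use the count sketch~\cite{CCF04} with bitwise decoding, as in Pagh's compressed matrix multiplication~\cite{Pag13}.

\paragraph{Other techniques that we use}

The rules defining separation are a form of Whitman's rules for the free lattice~\cite{Whi41}.
Describing the satisfaction of a formula by linear constraints is standard in the theory of span programs~\cite{KW93}.
The identity in Lemma~\ref{lem:split} is of the same kind as the constraints of the dual adversary bound in quantum query complexity~\cite{Rei09,Kot14}.
Lemma~\ref{lem:loo} uses the classical expression for leave-one-out residuals from linear regression (see~\cite{All74}).
Our formulas follow the recursion of Savitch~\cite{Sav70}, and rounding the split points of such a recursion is familiar from small-space approximation of edit distance~\cite{CJLZ20}.
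Finally, in Section~\ref{sec:metric} we answer some queries from the neighbor list of a nearby point.
Goswami et al.~\cite{GJP20} use this device, with the same loss of a factor $3$, to index $k$-nearest neighbors in general metrics.

\paragraph{Organization:}
Section~\ref{sec:prelim} defines separation and turns it into a matrix identity.
Section~\ref{sec:batch} proves Theorem~\ref{thm:formulas}, and Section~\ref{sec:metric} applies it to any metric whose balls have suitable formulas.
We construct these formulas for edit distance in Section~\ref{sec:edit} and for the Fr\'echet distance in Section~\ref{sec:frechet}.
Section~\ref{sec:conclusion} lists open problems.

\section{Preliminaries}\label{sec:prelim}

We write $\|\cdot\|$ for the Euclidean norm of a vector and the operator norm of a matrix.
The standard basis of $\mathbb{R}^N$ is $e_1,\dots,e_N$, and we abbreviate $e=e_1$.
We need two known algorithms.
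\begin{itemize}
\item A $\mu\times\mu^{0.29}$ matrix and a $\mu^{0.29}\times\mu$ matrix with $O(\log\mu)$-bit integer entries can be multiplied in time $\mu^{2+o(1)}$~\cite{Cop97}.
\item A nonsingular system of $q\le n^{O(1)}$ linear equations with $O(\log n)$-bit integer coefficients can be solved exactly with $O(q^3)$ operations on $O(q\log n)$-bit integers~\cite{Bar68}. With fast integer arithmetic this takes time $q^4n^{o(1)}$.
\end{itemize}

\begin{definition}[Formula]
A formula is a rooted tree in which every node is an AND gate, an OR gate, or a literal (a variable or its negation).
Literals have no children, and gates have any number of children.
An AND without children is true and an OR without children is false.
The size of a formula is its number of nodes.
\end{definition}

The nodes of a formula of size at most $N$ are given distinct numbers from $\{1,\dots,N\}$, with number $1$ for the root.
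We identify a node with the subformula below it.

\begin{definition}[Separation]\label{def:separated}
Separation, written $F\perp G$, is the smallest symmetric relation on formulas such that $F\perp G$ holds in each of the following cases:
\begin{enumerate}
\item[(S1)] $F$ is a variable and $G$ is its negation.
\item[(S2)] $F$ is an OR, and $F'\perp G$ for every child $F'$ of $F$.
\item[(S3)] $F$ is an AND, and $F'\perp G$ for some child $F'$ of $F$.
\end{enumerate}
\end{definition}

The empty OR is separated from every formula.
Applying the rules on both sides shows that two ORs are separated if \emph{all} pairs of their children are, and that two ANDs are separated if \emph{some} pair of their children is.
Dynamic programming over pairs of nodes decides whether $F\perp G$, and finds a derivation if there is one, in time $N^{O(1)}$.

\begin{definition}[Witness]
A witness for a formula $F$ and an assignment $b$ is a vector $w\in\{0,1\}^N$ with $w_1=1$ such that
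\begin{itemize}
\item $w_u$ is the sum of $w_{u'}$ over the children $u'$ of $u$, for every OR gate $u$,
\item $w_u=w_{u'}$ for every AND gate $u$ and every child $u'$ of $u$, and
\item $w_u=0$ for every literal $u$ that is false under $b$.
\end{itemize}
\end{definition}

If $F(b)=1$ then a witness exists.
Mark the root, all children of each marked AND, and exactly one true child of each marked OR.
All marked nodes are true, and the indicator vector of the marked nodes is a witness.

\subsection{A matrix identity for separated formulas}

For a formula $G$ and an assignment $b$, let $D_G(b)$ be the diagonal $N\times N$ matrix with a $1$ at each literal of $G$ that is true under $b$, and $0$ elsewhere.

\begin{lemma}[Splitting identity]\label{lem:split}
Let $F\perp G$ have size at most $N$.
In time $N^{O(1)}$ one can compute matrices $X_{FG},W_{FG},X_{GF},W_{GF}\in\{-1,0,1\}^{N\times N}$ such that for every assignment $b$ the matrices
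\[
H_{FG}(b)=X_{FG}+W_{FG}D_G(b),\qquad H_{GF}(b)=X_{GF}+W_{GF}D_F(b)
\]
have the following properties:
\begin{enumerate}
\item[(a)] $H_{FG}(b)+H_{GF}(b)^\T=ee^\T$.
\item[(b)] $w^\T H_{FG}(b)=0$ for every witness $w$ for $F$ and $b$.
\item[(c)] The entries of $H_{FG}(b)$ are in $\{-1,0,1\}$, so $\|H_{FG}(b)\|\le N$.
\end{enumerate}
Properties (b) and (c) also hold with $F$ and $G$ exchanged.
\end{lemma}

\begin{proof}
Fix a derivation of $F\perp G$.
It is a tree whose vertices are labeled by pairs $(u,v)$, where $u$ is a node of $F$ and $v$ is a node of $G$, and its root has label $(1,1)$.
No label occurs twice.
Indeed, each step moves down in one of the formulas, and different successors of a vertex move into disjoint subtrees of the same formula.

Start with zero matrices, and let each vertex $(u,v)$ contribute one term:
\begin{itemize}
\item If it applies (S2) or (S3) to $u$, with successors $(u',v)$ for $u'\in C$, add $\bigl(e_u-\sum_{u'\in C}e_{u'}\bigr)e_v^\T$ to $X_{FG}$.
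\item If it applies (S2) or (S3) to $v$, with successors $(u,v')$ for $v'\in C$, add $\bigl(e_v-\sum_{v'\in C}e_{v'}\bigr)e_u^\T$ to $X_{GF}$.
\item If it applies (S1), add $e_ue_v^\T$ to $W_{FG}$ and $e_ve_u^\T$ to $W_{GF}$.
\end{itemize}
In $X_{FG}+X_{GF}^\T+W_{FG}$, the term $e_ue_v^\T$ of a vertex is added once by the vertex and subtracted once by its parent.
Only the term of the root remains, so
\[
X_{FG}+X_{GF}^\T+W_{FG}=ee^\T\enspace .
\]
At an (S1) vertex exactly one of the literals $u$ and $v$ is true under $b$.
Hence $W_{FG}=W_{FG}D_G(b)+D_F(b)W_{FG}$.
Since $W_{FG}=W_{GF}^\T$, this proves~(a).

For (b), the vector $e_u-\sum_{u'\in C}e_{u'}$ is orthogonal to $w$, because $C$ is either the set of all children of an OR or a single child of an AND.
So $w^\T X_{FG}=0$.
A term $e_ue_v^\T$ of $W_{FG}$ survives multiplication by $D_G(b)$ only if $v$ is true.
In that case $u$ is false and $w_u=0$.

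Finally, entry $(u,v)$ of $X_{FG}$, $W_{FG}$ or $H_{FG}(b)$ receives at most one $+1$, from the vertex labeled $(u,v)$, and at most one $-1$, from the parent of that vertex.
This gives (c).
The construction is symmetric in $F$ and $G$.
\end{proof}

It will be important that $H_{FG}(b)$ depends on $b$ only through the literals of the \emph{second} formula.

\section{Batch evaluation of separated formulas}\label{sec:batch}

In this section we prove Theorem~\ref{thm:formulas}.
We select a few of the formulas as \emph{landmarks}, and use them to define a residual vector for each pair of a formula and an assignment.
The residual is large when the formula is satisfied, and it is small on average.
The residuals form a matrix of low rank, so the large ones can be found without computing them all.

\subsection{Landmarks and residuals}

Let $t$ be a positive integer, and put $s=t^2$ and $\lambda=Nt$.
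Fix an assignment $b$.
For a list $S=(G_1,\dots,G_p)$ of pairwise separated formulas, let $M_S$ be the matrix with $p\times p$ blocks
\[
(M_S)_{ij}=
\begin{cases}
\lambda I+\tfrac12ee^\T & \text{if } i=j,\\
H_{G_iG_j}(b) & \text{if } i\ne j.
\end{cases}
\]
The blocks $(i,j)$ and $(j,i)$ come from the same application of Lemma~\ref{lem:split}.
Let $\one=(e,\dots,e)$, with as many blocks as the context requires.
By Lemma~\ref{lem:split}(a), every real vector $z=(z_1,\dots,z_p)$ satisfies
\begin{align}
z^\T M_Sz&=\lambda\|z\|^2+\tfrac12\sum_i\langle e,z_i\rangle^2+\sum_{i<j}\langle e,z_i\rangle\langle e,z_j\rangle\notag\\
&=\lambda\|z\|^2+\tfrac12\langle\one,z\rangle^2\enspace .\label{eq:form}
\end{align}
In particular $\|M_Sz\|\ge\lambda\|z\|$, so $M_S$ is invertible.
For $z=M_S^{-1}\one$ the left side of (\ref{eq:form}) equals $\langle\one,z\rangle$, and so $\lambda\|z\|^2=\langle\one,z\rangle-\frac12\langle\one,z\rangle^2\le\frac12$.
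We have shown that
\begin{equation}\label{eq:inverse}
\|M_S^{-1}\|\le\frac1\lambda\qquad\text{and}\qquad\|M_S^{-1}\one\|^2\le\frac1{2\lambda}\enspace .
\end{equation}
The second bound does not grow with the length of the list.

\begin{definition}[Residual]
Let $S=(G_1,\dots,G_s)$, and suppose that $F,G_1,\dots,G_s$ are pairwise separated.
Write $M_S^{-1}\one=(y_1,\dots,y_s)$.
The residual of $F$ and $b$ with respect to the landmarks $S$ is
\[
r_S(F,b)=e-\sum_{j=1}^sH_{FG_j}(b)\,y_j\enspace .
\]
\end{definition}

The residual does not depend on the order of the landmarks.

\begin{lemma}[Satisfied formulas have large residuals]\label{lem:large}
If $F(b)=1$, then some coordinate of $r_S(F,b)$ is at least $1/N$.
\end{lemma}

\begin{proof}
Let $w$ be a witness.
By Lemma~\ref{lem:split}(b) we have $\langle w,r_S(F,b)\rangle=\langle w,e\rangle=1$.
The left side is a sum of at most $N$ coordinates of the residual.
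\end{proof}

\begin{lemma}[Leave-one-out bound]\label{lem:loo}
Let $G_0,\dots,G_s$ be pairwise separated, and let $S_i$ be this list with $G_i$ removed. Then
\[
\sum_{i=0}^s\|r_{S_i}(G_i,b)\|^2\le\tfrac92\lambda\enspace .
\]
\end{lemma}

\begin{proof}
Let $M$ be the matrix of the full list, and let $M^{-1}\one=z=(z_0,\dots,z_s)$.
Fix $i$ and move block $i$ to the front.
The system $Mz=\one$ becomes
\[
\begin{pmatrix}\lambda I+\frac12ee^\T&P\\ Q&M_{S_i}\end{pmatrix}
\begin{pmatrix}z_i\\ z'\end{pmatrix}
=\begin{pmatrix}e\\ \one\end{pmatrix},
\]
where $P$ is the row of blocks $H_{G_iG_j}(b)$ and $Q$ is the column of blocks $H_{G_jG_i}(b)$, for $j\ne i$.
The second equation gives $M_{S_i}^{-1}\one=z'+M_{S_i}^{-1}Qz_i$.
Together with the first equation this yields
\[
r_{S_i}(G_i,b)=e-PM_{S_i}^{-1}\one=\left(\lambda I+\tfrac12ee^\T-PM_{S_i}^{-1}Q\right)z_i\enspace .
\]
Each of $P$ and $Q$ consists of $s$ blocks of norm at most $N$, and so has norm at most $N\sqrt s=\lambda$.
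By the first bound in (\ref{eq:inverse}), the matrix in parentheses has norm at most $\lambda+\frac12+\lambda\le3\lambda$.
By the second bound, the sum in the lemma is at most $9\lambda^2\|z\|^2\le\frac92\lambda$.
\end{proof}

\subsection{Finding the large residuals}

The next lemma is a standard use of the count sketch~\cite{CCF04,Pag13}.
We include the short proof.

\begin{lemma}[Large entries of a product]\label{lem:sketch}
Let $Z=UV$, where $U$ is $p\times q$ and $V$ is $q\times n$.
Let $E\ge1$, $\tau=\lceil\log(p+1)\rceil$ and $R=\lceil8\tau E\rceil$.
With one multiplication of an $R\tau\times q$ matrix by $V$, and $O(\tau(pq+Rq+Rn))$ further operations, one can produce at most $R$ candidate rows for each column such that the following holds.
If column $b$ of $Z$ has squared norm at most $E$ and $|Z_{ib}|\ge1$, then $i$ is a candidate for $b$ with probability at least $1/2$.
\end{lemma}

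\begin{proof}
Give each row $i$ a bucket $h(i)\in\{1,\dots,R\}$ and a sign $\sigma_i$, all independent and uniform.
For each bucket $\beta$ and each bit position $j\le\tau$, form the sum of the rows $\sigma_iU_i$ such that $h(i)=\beta$ and bit $j$ of $i$ is $1$.
Multiply these $R\tau$ sums by $V$, and call the results $Y_{\beta,j,b}$.
For every $\beta$ and $b$, form the number whose $j$th bit is $1$ exactly if $|Y_{\beta,j,b}|\ge1/2$.
If it is a row index, it is a candidate for $b$.

Take $i$ and $b$ as in the statement.
Then $Y_{h(i),j,b}$ equals $\sigma_iZ_{ib}$ times bit $j$ of $i$, plus a contribution from the other rows.
That contribution has second moment at most $E/R$.
Its absolute value is therefore at least $1/2$ with probability at most $4E/R\le1/(2\tau)$.
With probability at least $1/2$ this happens for no $j$, and then bucket $h(i)$ yields the candidate $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formulas}]
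We may assume $N\le n$, since otherwise direct evaluation is fast enough.
Pad the input with empty ORs and dummy assignments, so that there are exactly $n$ formulas $F_1,\dots,F_n$ and $n$ assignments.
This does not increase $\Delta$.
For each separated pair of distinct indices we use one fixed derivation, computed deterministically when it is needed.
Let $t=\lceil n^{0.1}\rceil$, so that $s=O(n^{0.2})$.
One round of the algorithm has four steps.

\begin{enumerate}
\item Draw indices $i_1,\dots,i_s$ independently and uniformly, and let $G_j=F_{i_j}$ and $S=(G_1,\dots,G_s)$.
Call an index $a$ \emph{regular} if $a,i_1,\dots,i_s$ are distinct and their formulas are pairwise separated.
Evaluate each irregular formula on all assignments and report the satisfying pairs.
If no index is regular, end the round.

\item For each assignment $b$, solve $M_Sy=\one$.
Round each coordinate of $y$ to the nearest multiple of $1/(2sN^2n)$, and call the result $\tilde y(b)$.

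\item Let $Z$ be the matrix with a block of $N$ rows for each regular $a$ and a column for each $b$, whose $(a,b)$ block is
\[
2N\Bigl(e-\sum_{j=1}^sX_{F_aG_j}\cdot\tilde y_j(b)-\sum_{j=1}^sW_{F_aG_j}\cdot D_{G_j}(b)\,\tilde y_j(b)\Bigr)\enspace .
\]
In each product, the factor before the dot does not depend on $b$ and the factor after it does not depend on $a$.
This gives a factorization $Z=UV$ with inner dimension $q=2sN+1$.
Compute $U$ and $V$, but not $Z$.

\item Apply Lemma~\ref{lem:sketch} with $E=84N^3n/t$.
Whenever a row in the block of $a$ is a candidate for $b$, evaluate $F_a(b)$ and report the pair if the value is~$1$.
\end{enumerate}

\emph{Correctness.}
Only satisfying pairs are reported.
Fix an assignment $b$, and let $i_0$ be one more independent uniform index.
The event that $i_0$ is regular is invariant under permutations of $i_0,\dots,i_s$, and so is the distribution of these indices.
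On this event, all $s+1$ terms in Lemma~\ref{lem:loo} therefore have the same expectation.
It follows that
\begin{equation}\label{eq:energy}
\E\Bigl[\,\sum_{a\text{ regular}}\|r_S(F_a,b)\|^2\Bigr]\le n\cdot\frac{9\lambda}{2(s+1)}\le\frac{5Nn}{t}\enspace .
\end{equation}

By Lemma~\ref{lem:split}(c), the rounding in step 2 changes a coordinate of a residual by at most $sN/(2sN^2n)=1/(2Nn)$.
So each entry of $Z$ is within $1/n$ of the corresponding coordinate of $2N\,r_S(F_a,b)$.
By (\ref{eq:energy}), the expected squared norm of column $b$ is at most
\[
2\cdot4N^2\cdot\frac{5Nn}{t}+2\cdot\frac{nN}{n^2}\le\frac{42N^3n}{t}=\frac E2\enspace .
\]
By Markov's inequality it is at most $E$ with probability at least $1/2$.

Suppose this happens, and let $F_a(b)=1$.
If $a$ is irregular, the pair is reported in step 1.
If $a$ is regular, then by Lemma~\ref{lem:large} the $(a,b)$ block of $Z$ has an entry of value at least $2-1/n\ge1$, and step 4 reports the pair with probability at least $1/2$.
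Thus a round reports any given satisfying pair with probability at least $1/4$.
After $O(\log n)$ independent rounds, all satisfying pairs have been reported with high probability.

\emph{Running time.}
We omit factors $n^{o(1)}N^{O(1)}$.
Two random indices are equal or not separated with probability at most $(\Delta+n)/n^2$.
By a union bound over the $\binom{s+1}{2}\le s^2$ pairs among $i_0,\dots,i_s$, the expected number of irregular indices is at most $s^2(\Delta+n)/n$.
Step 1 thus takes expected time $ns+s^2(\Delta+n)$, which is $O(n^{0.4}\Delta+n^{1.4})$.
Step 2 takes time $ns^4=O(n^{1.8})$, and step 3 takes time $ns$.

In step 4, the entries of both matrices are $O(\log n)$-bit integers once the common denominator is cleared.
Up to the omitted factors, we multiply an $n^{0.9}\times n^{0.2}$ matrix by an $n^{0.2}\times n$ matrix.
We cut this into $n^{0.1}$ products of shape $n^{0.9}\times n^{0.2}\times n^{0.9}$.
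Since $0.2<0.29\cdot0.9$, each of them takes time $n^{1.8+o(1)}$.
There are $n^{0.9}$ candidates to check for each of the $n$ columns.
Step 4 therefore takes time $n^{1.9}$.
\end{proof}

\section{From formulas to nearest neighbors}\label{sec:metric}

Consider a symmetric function $\dist$ with nonnegative integer values that obeys the triangle inequality.
We assume that every point has a \emph{length}, and that points of the same length are encoded as assignments to a common set of variables.

\begin{definition}[Ball formulas]
The space has ball formulas of size $N$ and slack $\kappa\ge1$ if there are at most $N$ lengths, distances can be computed in time $N^{O(1)}$, and the following holds.
Given a point $a$, an integer $\rho\ge0$ and a length $\ell$, one can construct in time $N^{O(1)}$ a formula $F^\ell_{a,\rho}$ of size at most $N$ such that:
\begin{enumerate}
\item[(B1)] If $b$ has length $\ell$ and $\dist(a,b)\le\rho$, then $F^\ell_{a,\rho}(b)=1$.
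\item[(B2)] If $\dist(a,a')>\kappa(\rho+\rho')$, then $F^\ell_{a,\rho}\perp F^\ell_{a',\rho'}$.
\end{enumerate}
\end{definition}

\begin{lemma}[General metrics]\label{lem:metric}
Suppose the space has ball formulas of size $N$ and slack $\kappa$, and let $k\le n^{2/5}$.
Then batch $(3\kappa,k)$-NN and the $(2\kappa,k)$-NN graph problem can be solved in time $n^{1.9+o(1)}N^{O(1)}$.
\end{lemma}

\begin{proof}
Let $c=3\kappa$ in the batch problem.
In the graph problem let $c=2\kappa$ and $A=B$, and exclude $a$ itself whenever we speak of the data points for the query $a$.
Let $C$ be a large constant, and assume that $n$ is large.

\emph{Choosing the radii.}
Sample each data point independently with probability $Ck\log n/\sqrt n$, and compute the distances from all queries to the sample.
In expectation this takes $O(n^{1.5}k\log n)=O(n^{1.9}\log n)$ distance computations.
For a query $a$, let $u_a$ be its $k$th smallest distance to a sampled data point, and let $B_a$ be the set of data points at distance less than $u_a$ from $a$.
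By a Chernoff bound, with high probability at least $k$ of the $\lfloor\sqrt n\rfloor$ data points nearest to $a$ are sampled, for every $a$.
In that case $|B_a|\le\sqrt n$.

If $u_a=0$, the sample already contains an exact answer for $a$, and we discard this query.
Otherwise let $\rho_a$ be the largest integer below $u_a/c$.
It suffices to find all data points within distance $\rho_a$ of $a$.
If there are at least $k$, we return the $k$ nearest, which is exact.
If there are fewer, then $r_k(a)\ge\rho_a+1\ge u_a/c$, and the $k$ nearest sampled points are a valid answer.

Say that two distinct queries $a,a'$ \emph{conflict} if $\dist(a,a')\le\kappa(\rho_a+\rho_{a'})$.
We next arrange that there are at most $2n^{1.5}$ ordered conflicting pairs.

\emph{Conflicts in the graph problem.}
If $a$ and $a'$ conflict and $\rho_a\ge\rho_{a'}$, then $\dist(a,a')\le2\kappa\rho_a<u_a$.
So $a'\in B_a$, and the bound holds already.

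\emph{Conflicts in the batch problem.}
Sample each query independently with probability $C\log n/\sqrt n$.
For each sampled query $a_0$, compute $B_{a_0}$ by a scan.
Suppose that a query $a$ conflicts with a sampled $a_0$ for which $\rho_{a_0}\ge\rho_a$.
Every data point $b$ with $\dist(a,b)\le\rho_a$ then satisfies
\[
\dist(a_0,b)\le\kappa(\rho_{a_0}+\rho_a)+\rho_a\le3\kappa\rho_{a_0}<u_{a_0}\enspace .
\]
So we find all such $b$ by scanning $B_{a_0}$ for one such $a_0$, and we discard the query~$a$.
All this takes $O(n^{1.5}\log n)$ distance computations in expectation.
With high probability, every query that conflicts with more than $\sqrt n$ queries of at least its own radius is discarded.
Charging each remaining conflict to a query of smaller or equal radius gives the claimed bound.

\emph{The remaining queries.}
For each length $\ell$, apply Theorem~\ref{thm:formulas} to the formulas $F^\ell_{a,\rho_a}$ of the remaining queries and the data points of length $\ell$.
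By (B2) we have $\Delta\le2n^{1.5}$, so the time is $n^{1.9+o(1)}N^{O(1)}$.
This also bounds the expected number of pairs listed.
By (B1), these include all pairs with $\dist(a,b)\le\rho_a$, and we identify them by computing the distance of each listed pair.

If one of the sampling guarantees fails, the time is still at most $n^3N^{O(1)}$ (we stop if some $u_a$ is undefined).
For large $C$ this contributes a negligible amount to the expectation.
\end{proof}

\section{Formulas for edit distance}\label{sec:edit}

We now prove Theorem~\ref{thm:edit}.
We use three standard properties of edit distance, which follow by concatenating or cutting alignments:
\begin{enumerate}
\item[(E1)] $\ed(x_1x_2,y_1y_2)\le\ed(x_1,y_1)+\ed(x_2,y_2)$.
\item[(E2)] For all $x,y_1,y_2$ there is a split $x=x_1x_2$ for which (E1) is an equality.
\item[(E3)] $\bigl||x|-|y|\bigr|\le\ed(x,y)$.
\end{enumerate}

The idea is to cut the unknown string $b$ in the middle, guess where to cut $a$ and how to share the radius between the halves, and recurse.
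All formulas cut $b$ at the same places, and this is what makes them separated.
Trying every guess gives size $m^{O(\log m)}$.
To get a smaller size we try only guesses on a grid whose spacing is proportional to the current radius.

We may assume that $1/\epsilon$ is an integer.
Put $h=\lceil\log m\rceil$ and $\eta=\epsilon/(6h)$, so that
\begin{equation}\label{eq:slack}
(1+\eta)^h\le\exp(\epsilon/6)\le1+\epsilon/3\enspace .
\end{equation}
A string $b$ of length $\ell$ is encoded by the $L$ bits of each of its symbols.
For an interval $J\subseteq\{1,\dots,\ell\}$, let $b_J$ be the corresponding substring.
If $|J|\ge2$, let $J_1$ consist of the first $\lceil|J|/2\rceil$ positions of $J$, and let $J_2$ consist of the rest.

For a string $x$, a nonempty interval $J$ and an integer $\rho\ge0$, we define a formula $\Phi(x,J,\rho)$ as follows.
\begin{itemize}
\item Let $J=\{j\}$.
If $\rho\ge\max(|x|,1)$, the formula is the empty AND.
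Otherwise it is an OR with one child for each symbol $\sigma$ that occurs in $x$ and has $\ed(x,\sigma)\le\rho$.
This child is the AND of the $L$ literals that express $b_j=\sigma$.

\item Let $|J|\ge2$, and put $g=1+\lfloor\eta\rho/4\rfloor$.
An \emph{option} is a split $x=x_1x_2$ together with integers $\rho_1,\rho_2\ge0$, such that $|x_1|$, $\rho_1$ and $\rho_2$ are multiples of $g$ and
\[
\bigl||x_1|-|J_1|\bigr|\le\rho+g,\qquad\rho_1+\rho_2\le(1+\eta)\rho\enspace .
\]
The parts $x_1$ and $x_2$ may be empty. We set
\[
\Phi(x,J,\rho)=\bigvee_{\text{options}}\Bigl(\Phi(x_1,J_1,\rho_1)\wedge\Phi(x_2,J_2,\rho_2)\Bigr)\enspace .
\]
\end{itemize}
Every symbol $\sigma$ has $\ed(x,\sigma)\le\max(|x|,1)$, with equality if $\sigma$ does not occur in~$x$.
Hence $\Phi(x,\{j\},\rho)$ is true exactly when $\ed(x,b_j)\le\rho$.

\begin{lemma}[Containment]\label{lem:contain}
If $\ed(x,b_J)\le\rho$, then $b$ satisfies $\Phi(x,J,\rho)$.
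\end{lemma}

\begin{proof}
We use induction on $|J|$, the case $|J|=1$ being done.
By (E2) there is a split $x=x_1^*x_2^*$ such that the distances $\delta_i=\ed(x_i^*,b_{J_i})$ satisfy $\delta_1+\delta_2\le\rho$.
By (E3) we have $\bigl||x_1^*|-|J_1|\bigr|\le\rho$.

Move the split point left by at most $g-1$ positions, to get a split $x=x_1x_2$ in which $|x_1|$ is a multiple of $g$.
Then $\ed(x_i,b_{J_i})\le\delta_i+g-1$ for $i=1,2$.
Let $\rho_i$ be $\ed(x_i,b_{J_i})$ rounded up to a multiple of $g$.
We obtain
\[
\rho_1+\rho_2\le\rho+4(g-1)\le(1+\eta)\rho\enspace .
\]
So we have found an option, and by induction $b$ satisfies both of its subformulas.
\end{proof}

\begin{lemma}[Separation]\label{lem:sep}
Let $i\ge0$ be an integer with $|J|\le2^i$.
If $\ed(x,x')>(1+\eta)^i(\rho+\rho')$, then $\Phi(x,J,\rho)\perp\Phi(x',J,\rho')$.
\end{lemma}

\begin{proof}
We use induction on $|J|$.
First let $|J|=1$.
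By the triangle inequality, no symbol satisfies both formulas.
If one of them is the empty AND, the other must be the empty OR, and they are separated.
Otherwise both are ORs, and any child of the first and any child of the second describe different symbols.
These two children contain opposite literals, so they are separated.

Now let $|J|\ge2$, so that $i\ge1$ and $|J_1|,|J_2|\le2^{i-1}$.
Both formulas are ORs.
Take any option $(x_1,x_2,\rho_1,\rho_2)$ of the first and any option $(x_1',x_2',\rho_1',\rho_2')$ of the second.
By (E1),
\begin{align*}
\ed(x_1,x_1')+\ed(x_2,x_2')&\ge\ed(x,x')\\
&>(1+\eta)^{i-1}\bigl((\rho_1+\rho_1')+(\rho_2+\rho_2')\bigr)\enspace .
\end{align*}
So $\ed(x_j,x_j')>(1+\eta)^{i-1}(\rho_j+\rho_j')$ for some $j\in\{1,2\}$.
By induction $\Phi(x_j,J_j,\rho_j)\perp\Phi(x_j',J_j,\rho_j')$, and hence the ANDs of the two options are separated.
This holds for every pair of options, so the two ORs are separated.
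\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:edit}]
For $1\le\ell\le m$, let $F^\ell_{a,\rho}=\Phi(a,\{1,\dots,\ell\},\rho)$.
By Lemmas~\ref{lem:contain} and~\ref{lem:sep} and by (\ref{eq:slack}), properties (B1) and (B2) hold with $\kappa=1+\epsilon/3$.
For $\ell=0$, take the empty AND if $|a|\le\rho$ and the empty OR otherwise.
Here (B1) is clear, and (B2) follows from $\ed(a,a')\le|a|+|a'|$.

It remains to bound the size.
Since $\rho/g<4/\eta$, there are at most $8/\eta+3$ choices for each of $|x_1|$, $\rho_1$ and $\rho_2$.
So there are at most $K=(8/\eta+3)^3$ options.
A formula for a single position has size $O(mL)$, and each of the at most $h$ levels of the recursion multiplies the size by at most $4K$.
We may therefore take
\[
N=O\bigl((4K)^h\,mL\bigr)=m^{O(\log\log m+\log(1/\epsilon))}\log n\enspace .
\]
The formulas can be built in time $N^{O(1)}$ by following the definition, and a distance can be computed in time $O(m^2)$.
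Lemma~\ref{lem:metric} now gives the factors $3\kappa=3+\epsilon$ and $2\kappa\le2+\epsilon$ in the stated time.

For the second claim take $\epsilon=1/(m+1)$.
Then $\epsilon\,r_k(a)<1$, since $r_k(a)\le m$.
Distances are integers, so a distance of at most $(3+\epsilon)r_k(a)$ is at most $3r_k(a)$.
The same applies to factor $2$.
\end{proof}

\section{Formulas for the discrete Fr\'echet distance}\label{sec:frechet}

A \emph{curve} is a nonempty sequence of vertices in $\{0,\dots,2^L-1\}^d$, encoded by the bits of its coordinates.
A \emph{coupling} of curves $x$ and $y$ is a sequence of index pairs from $(1,1)$ to $(|x|,|y|)$ in which every step increases each index by $0$ or $1$.
Its cost is the largest $\ell_\infty$ distance between two paired vertices.
The discrete Fr\'echet distance $\fr(x,y)$ is the least cost of a coupling.
It obeys the triangle inequality and can be computed in time $O(dm^2)$~\cite{EM94}.

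A \emph{cut} of $x$ is a pair $(x_1,x_2)$ of a nonempty prefix and a nonempty suffix that together cover $x$ and share at most one position.
A curve has at most $2m$ cuts.
Cuts have two properties analogous to (E1) and (E2):
\begin{enumerate}
\item[(F1)] For any cuts $(x_1,x_2)$ of $x$ and $(x_1',x_2')$ of $x'$, we have
\[
\fr(x,x')\le\max\bigl(\fr(x_1,x_1'),\fr(x_2,x_2')\bigr)\enspace .
\]
\item[(F2)] If $y=y_1y_2$ with both parts nonempty, then $x$ has a cut $(x_1,x_2)$ with $\fr(x_i,y_i)\le\fr(x,y)$ for $i=1,2$.
\end{enumerate}
For (F1), concatenate two optimal couplings; the step between them increases each index by $0$ or $1$.
For (F2), break an optimal coupling at the step where it passes from $y_1$ to $y_2$.

\begin{proof}[Proof of Theorem~\ref{thm:frechet}]
We define formulas $\Psi(x,J,\rho)$, with $J_1$ and $J_2$ as in Section~\ref{sec:edit}.
For $|J|\ge2$, let
\[
\Psi(x,J,\rho)=\bigvee_{\text{cuts }(x_1,x_2)\text{ of }x}\Bigl(\Psi(x_1,J_1,\rho)\wedge\Psi(x_2,J_2,\rho)\Bigr)\enspace .
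\]
For $J=\{j\}$, the formula is an AND with one child for each vertex $p$ of $x$ and each coordinate $i$.
This child tests whether coordinate $i$ of $b_j$ lies in
\[
[p_i-\rho,p_i+\rho]\cap\{0,\dots,2^L-1\}\enspace .
\]
The set is a union of $O(L)$ dyadic intervals.
We write the test as an OR over these intervals, and each dyadic interval as the AND of the literals that fix its leading bits.

The formula for $J=\{j\}$ is true exactly when $\fr(x,b_j)\le\rho$.
By (F2) and induction, $b$ satisfies $\Psi(x,J,\rho)$ whenever $\fr(x,b_J)\le\rho$.

Next we show, by induction on $|J|$, that $\fr(x,x')>\rho+\rho'$ implies $\Psi(x,J,\rho)\perp\Psi(x',J,\rho')$.
Let $|J|=1$.
There are vertices $p$ of $x$ and $p'$ of $x'$ and a coordinate $i$ with $|p_i-p_i'|>\rho+\rho'$, as otherwise every coupling would cost at most $\rho+\rho'$.
The two corresponding tests are for disjoint sets.
Two disjoint dyadic intervals fix some bit to opposite values.
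So the two tests are separated, and hence so are the two ANDs.
Now let $|J|\ge2$.
For any cut of $x$ and any cut of $x'$, property (F1) gives $j\in\{1,2\}$ with $\fr(x_j,x_j')>\rho+\rho'$.
By induction the corresponding subformulas are separated.
So every pair of children of the two ORs is separated, as required.

Thus $F^\ell_{a,\rho}=\Psi(a,\{1,\dots,\ell\},\rho)$ are ball formulas with slack $\kappa=1$.
Their size is $O\bigl((8m)^{\lceil\log m\rceil}\,mdL^2\bigr)$, and the theorem follows from Lemma~\ref{lem:metric}.
\end{proof}

\paragraph{Tightness of the factors:}
We recall the known reduction, which combines lower bounds for $\ell_\infty$~\cite{Ind01,DKL18} with the embedding of $\ell_\infty$ into curves on a line (see~\cite{DS17}).
Take two sets of $n$ vectors in $\{0,1\}^m$, with $m=\lceil\log^2n\rceil$.
Under the Orthogonal Vectors Hypothesis, no truly subquadratic algorithm decides whether a vector $x$ of the first set is orthogonal to a vector $y$ of the second.
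Map $x$ to the curve whose $i$th vertex is $10i+2x_i$, and $y$ to the curve whose $i$th vertex is $10i+1-2y_i$.
Vertices with different indices are at distance at least $7$, so it is optimal to pair equal indices.
The two curves are at distance $1$ if $x$ and $y$ are orthogonal, and at distance $3$ otherwise.
Distinct vectors from the same set give curves at distance $2$.
So the instance is decided by any factor below $3$ for the batch problem, and by any factor below $2$ for the graph problem on the union.
For these curves Theorem~\ref{thm:frechet} attains factors $3$ and $2$ in time $n^{1.9+o(1)}$.

\section{Conclusion and open problems}\label{sec:conclusion}

We have seen that a short syntactic proof of the triangle inequality can take the place of an embedding, and that it gives truly subquadratic nearest neighbor algorithms with factors $3$ and $2$.
The main question that remains is whether a constant factor for edit distance is possible in time $n^{2-\delta}m^{O(1)}$.
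By Lemma~\ref{lem:metric} it would suffice to construct ball formulas of polynomial size and constant slack.
A second question is whether batching is necessary: our method does not give a data structure that answers a single query in time $n^{1-\delta}$.

\begin{thebibliography}{99}
\small

\bibitem{All74}
D.~M. Allen.
The relationship between variable selection and data augmentation and a method for prediction.
\emph{Technometrics}, 16(1), 1974.

\bibitem{ACW16}
J.~Alman, T.~M. Chan, and R.~Williams.
Polynomial representations of threshold functions and algorithmic applications.
In \emph{FOCS}, 2016.

\bibitem{Bar68}
E.~H. Bareiss.
Sylvester's identity and multistep integer-preserving Gaussian elimination.
\emph{Mathematics of Computation}, 22, 1968.

\bibitem{CDGKS18}
D.~Chakraborty, D.~Das, E.~Goldenberg, M.~Kouck\'y, and M.~Saks.
Approximating edit distance within constant factor in truly sub-quadratic time.
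In \emph{FOCS}, 2018.

\bibitem{CCF04}
M.~Charikar, K.~Chen, and M.~Farach-Colton.
Finding frequent items in data streams.
\emph{Theoretical Computer Science}, 312(1), 2004.

\bibitem{CGLRR19}
L.~Chen, S.~Goldwasser, K.~Lyu, G.~N. Rothblum, and A.~Rubinstein.
Fine-grained complexity meets IP = PSPACE.
In \emph{SODA}, 2019.

\bibitem{CJLZ20}
K.~Cheng, Z.~Jin, X.~Li, and Y.~Zheng.
Space efficient deterministic approximation of string measures.
arXiv:2002.08498, 2020.

\bibitem{Cop97}
D.~Coppersmith.
Rectangular matrix multiplication revisited.
\emph{Journal of Complexity}, 13(1), 1997.

\bibitem{DKL18}
R.~David, Karthik C.~S., and B.~Laekhanukit.
On the complexity of closest pair via polar-pair of point-sets.
In \emph{SoCG}, 2018.

\bibitem{DS17}
A.~Driemel and F.~Silvestri.
Locality-sensitive hashing of curves.
In \emph{SoCG}, 2017.

\bibitem{EM94}
T.~Eiter and H.~Mannila.
Computing discrete Fr\'echet distance.
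Technical Report CD-TR 94/64, TU Vienna, 1994.

\bibitem{FFK20}
A.~Filtser, O.~Filtser, and M.~J. Katz.
Approximate nearest neighbor for curves: simple, efficient, and deterministic.
In \emph{ICALP}, 2020.

\bibitem{GJP20}
M.~Goswami, R.~Jacob, and R.~Pagh.
On the I/O complexity of the $k$-nearest neighbor problem.
In \emph{PODS}, 2020.

\bibitem{Ind01}
P.~Indyk.
On approximate nearest neighbors under $\ell_\infty$ norm.
\emph{Journal of Computer and System Sciences}, 63(4), 2001.

\bibitem{Ind02}
P.~Indyk.
Approximate nearest neighbor algorithms for Fr\'echet distance via product metrics.
In \emph{SoCG}, 2002.

\bibitem{Ind04}
P.~Indyk.
Approximate nearest neighbor under edit distance via product metrics.
In \emph{SODA}, 2004.

\bibitem{IM98}
P.~Indyk and R.~Motwani.
Approximate nearest neighbors: towards removing the curse of dimensionality.
In \emph{STOC}, 1998.

\bibitem{KW93}
M.~Karchmer and A.~Wigderson.
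On span programs.
In \emph{Structure in Complexity Theory}, 1993.

\bibitem{Kot14}
R.~Kothari.
An optimal quantum algorithm for the oracle identification problem.
In \emph{STACS}, 2014.

\bibitem{McC21}
S.~McCauley.
Approximate similarity search under edit distance using locality-sensitive hashing.
In \emph{ICDT}, 2021.

\bibitem{OAIed}
OpenAI.
An almost-linear approximation scheme for edit distance.
Preprint, \texttt{github.com/openai/math}, September 2026.

\bibitem{OAIl1}
OpenAI.
Edit distance in $\ell_1$: matching bounds up to constants in the exponent.
Preprint, \texttt{github.com/openai/math}, September 2026.

\bibitem{OR07}
R.~Ostrovsky and Y.~Rabani.
Low distortion embeddings for edit distance.
\emph{Journal of the ACM}, 54(5), 2007.

\bibitem{Pag13}
R.~Pagh.
Compressed matrix multiplication.
\emph{ACM Transactions on Computation Theory}, 5(3), 2013.

\bibitem{Rei09}
B.~W. Reichardt.
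Span programs and quantum query complexity: the general adversary bound is nearly tight for every Boolean function.
In \emph{FOCS}, 2009.

\bibitem{Rub18}
A.~Rubinstein.
Hardness of approximate nearest neighbor search.
In \emph{STOC}, 2018.

\bibitem{Sav70}
W.~J. Savitch.
Relationships between nondeterministic and deterministic tape complexities.
\emph{Journal of Computer and System Sciences}, 4(2), 1970.

\bibitem{SS18}
M.~Steinegger and J.~S\"oding.
Clustering huge protein sequence sets in linear time.
\emph{Nature Communications}, 9:2542, 2018.

\bibitem{Val15}
G.~Valiant.
Finding correlations in subquadratic time, with applications to learning parities and the closest pair problem.
\emph{Journal of the ACM}, 62(2), 2015.

\bibitem{Whi41}
P.~M. Whitman.
Free lattices.
\emph{Annals of Mathematics}, 42(1), 1941.

\end{thebibliography}

\end{document}
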